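\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,enumitem}
\setenumerate[0]{label=(\roman*)}
\newtheorem{quoted}{Theorem}
\renewcommand{\thequoted}{\Alph{quoted}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\mes}{\mathsf m}
\newcommand{\eps}{\varepsilon}
\newcommand{\gau}[1]{\llbracket #1\rrbracket}
\newcommand{\bau}[1]{\langle #1\rangle}
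\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\SL}{SL}

\title{Equidistribution of random walks on nilmanifold bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G=L\ltimes N$ be a perfect Lie group, where $L$ is semisimple without compact factors and $N$ is nilpotent. Let $G/\Lambda$ be a nilmanifold bundle over a finite volume quotient of $L$. We prove that a random walk on $G/\Lambda$ which is Zariski dense modulo $N$ equidistributes in law at an exponential rate, unless it fails to do so on the base or it meets an explicit horizontal obstruction. The step of $N$, the action of $L$ on its centre and the translation parts of the walk are unrestricted. Together with a theorem of B\'enard and He, this gives an effective Benoist--Quint theorem for algebraic walks on the space of affine lattices, on quotients of Jacobi groups, and on every such arithmetic bundle with $L$ simple.
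\end{abstract}

\maketitle

\section{Introduction}

This paper is about random walks on homogeneous spaces of Lie groups that have both a semisimple part and a radical. Let $L$ be a connected semisimple linear Lie group without compact factors, acting by automorphisms on a non-trivial connected, simply connected nilpotent Lie group $N$. We assume that $G=L\ltimes N$ is perfect. Equivalently, $L$ fixes no non-zero vector of $V=N/[N,N]$. Let $\Lambda_L$ be a lattice in $L$ preserving a lattice $\Lambda_N$ of $N$, and put
\[\Lambda=\Lambda_L\ltimes\Lambda_N,\qquad X=G/\Lambda,\qquad Y=L/\Lambda_L .\]
The projection $\pi\colon X\to Y$ is a bundle whose fibre is the nilmanifold $M=N/\Lambda_N$. Up to finite covers, every arithmetic quotient of a perfect algebraic group without compact real factors has this form. The basic example is the space of affine lattices in $\R^d$.

Fix right-invariant Riemannian metrics on $G$ and $L$ and write $|g|=e^{d(g,1)}$. A bar denotes projection to $L$. Throughout, $\mu$ is a probability measure on $G$, $\Gamma$ is the group generated by its support, and we assume that
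\begin{equation}\label{eq:standing}
\int|g|^\beta\,d\mu(g)<\infty\text{ for some }\beta>0,\qquad \bar\Gamma\text{ is Zariski dense in }L .
\end{equation}
We ask how fast $\mu^{*n}*\delta_x$ approaches the Haar probability measure $\mes_X$, for a prescribed point $x$.

When $\mu$ is compactly supported in $L$, Benoist and Quint \cite{BQ1,BQ3} showed that the Ces\`aro averages converge to a homogeneous measure. Eskin and Lindenstrauss \cite{EL} classified stationary measures beyond the semisimple case. These results give no rate. Rates have been obtained at the two extremes. For tori this began with Bourgain, Furman, Lindenstrauss and Mozes \cite{BFLM}; see also \cite{HS2}. For quotients of simple groups it is due to B\'enard and He \cite{BH1,BH2}. In between, there are effective theorems for unipotent orbits and expanding horospheres in spaces of affine lattices, by Str\"ombergsson \cite{Str}, Str\"ombergsson and Vishe \cite{SV} and Kim \cite{Kim}. We know of no earlier rate of convergence to $\mes_X$ from a prescribed point, for a finitely supported $\mu$, on any space $X$ as above.

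Our starting point is the theorem of He, Lakrec and Lindenstrauss \cite[Theorem 1.1]{HLL}. It lifts quantitative equidistribution along a central extension of nilmanifolds, provided the action on the centre grows slowly compared with the spectral gap. They conjecture that this growth condition can be dispensed with. We prove a lifting theorem for $X\to Y$ which has no such condition. It also crosses the abelian layer $V$, where a new obstruction appears.

\subsection{Singular points}
Let $\Delta$ be the image of $\Lambda_N$ in $V$. An element $g\in G$ acts on $V$ by an affine map $v\mapsto\bar gv+\tau(g)$. Let $\cE$ be the algebra of endomorphisms of $V$ commuting with $L$, and $\cE_\Z$ the subring mapping $\Delta$ into itself. Its elements play the part of horizontal characters. To $\chi\in\cE_\Z$ and $x=h\Lambda$ we attach the affine lattice
\[\Delta_x^\chi=\bar h\Delta+\chi\tau(h)\subset V .\]
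The group $G$ acts linearly on $\cE\oplus V$ by
\[g(\chi,v)=(\chi,g\cdot_\chi v),\qquad g\cdot_\chi v=\bar gv+\chi\tau(g),\]
and $g\cdot_\chi\Delta^\chi_x=\Delta^\chi_{gx}$. Let $\cF\subset\cE\oplus V$ be the space of $\Gamma$-fixed vectors, and let $D_\chi(v)$ be the distance from $(\chi,v)$ to $\cF$. If $\mu$ is carried by $L$, then $D_\chi(v)=|v|$. If $\mu$ has finite support, then $D_\chi(v)$ is comparable to the maximum of $|g\cdot_\chi v-v|$ over that support.

\begin{defn}
A point $x\in X$ is \emph{$(R,r)$-singular} if there are $\chi\in\cE_\Z$ and $v\in\Delta_x^\chi$ with $0<\|\chi\|\le R$ and $D_\chi(v)\le r$.
\end{defn}

This depends only on the image of $x$ in the torus bundle $G/[N,N]\Lambda$. If $r=0$, the walk from $x$ never leaves the proper closed set $\{x':v\in\Delta^\chi_{x'}\}$, so it cannot equidistribute.

\subsection{Statement of the main result}
Let $\cW(\nu,\nu')$ be the supremum of $|\int f\,d\nu-\int f\,d\nu'|$ over the functions with Lipschitz norm $\|f\|_\infty+\mathrm{Lip}(f)\le1$. Put $\hgt(y)=\min\{|l|:l\Lambda_L=y\}$ and $\hgt(x)=\hgt(\pi x)$. Let $\lambda_V$ be the least top Lyapunov exponent of $\bar\mu$ on a non-zero $L$-submodule of $V$. It is positive by Furstenberg's theorem.

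\begin{thm}\label{thm:main}
Assume \eqref{eq:standing} and let $0<\lambda<\lambda_V$. There is $C>1$ with the following property. Let $t\in(0,\frac12)$ and $n\ge C\log\frac1t$, and let $\nu$ be a probability measure on $X$ supported in $\{\hgt\le e^{n/C}\}$. If
\[\cW(\mu^{*n}*\nu,\mes_X)>t,\]
then one of the following holds.
\begin{enumerate}
\item $\cW(\bar\mu^{*n'}*\pi_*\nu,\mes_Y)>t^C$ for some $n'\in[n-C\log\frac1t,n]$.
\item The $(t^{-C},e^{-\lambda n})$-singular points have $\nu$-measure at least $t^C$.
\end{enumerate}
\end{thm}

No algebraicity is required of $\mu$, and the Zariski closure of $\Gamma$ need not be semisimple. The theorem says nothing when the base point has a finite orbit, which is the situation of the conjecture in \cite{HLL}. We do not compute $C$.

\subsection{The case of a simple group}
When $L$ is simple, alternative (i) is understood.

\begin{quoted}[B\'enard--He {\cite[Theorems 1.2 and 1.3]{BH2}}]\label{thm:BH}
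Suppose that $L$ is simple.
\begin{enumerate}
\item If $\nu$ is a compactly supported probability measure on $Y$ with $\nu(B(y,r))\ll r^\kappa$ for some $\kappa>0$ and all $y,r$, then $\cW(\bar\mu^{*n}*\nu,\mes_Y)$ decays exponentially.
\item Suppose that $\Lambda_L$ is arithmetic, that $\bar\mu$ has finite support, and that $\Ad\bar\Gamma$ and $\Ad\Lambda_L$ have algebraic entries in a common basis. Let $O_R$ be the union of the $\bar\Gamma$-orbits with at most $R$ points. There is $A$ such that $\cW(\bar\mu^{*n}*\delta_y,\mes_Y)\le1/R$ whenever $R\ge2$ and
\[n\ge A\log R+A\max\{|\log d(y,O_{R^A})|,\ \log\hgt(y)\}.\]
The first entry of the maximum is omitted if $O_{R^A}$ is empty.
\end{enumerate}
\end{quoted}

\subsection{Consequences of the main theorem}

\begin{coro}\label{cor:simple}
Under the hypotheses of Theorem~\ref{thm:BH}(ii), for $0<\lambda<\lambda_V$ there is $C$ such that the following holds. If $t\in(0,\frac12)$, $n\ge C\log(\hgt(x)/t)$ and $\cW(\mu^{*n}*\delta_x,\mes_X)>t$, then either $\pi(x)$ is within $e^{-n/C}$ of a $\bar\Gamma$-orbit with at most $t^{-C}$ points, or $x$ is $(t^{-C},e^{-\lambda n})$-singular.

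If moreover $\Gamma$ is Zariski dense in $G$ and has no finite orbit in $Y$, then for some $c>0$,
\[\cW(\mu^{*n}*\delta_x,\mes_X)\ll\hgt(x)e^{-cn}\qquad\text{for all }x\in X,\ n\ge1 .\]
\end{coro}

The next statements need no arithmetic hypothesis on $\mu$.

\begin{coro}\label{cor:general}
\begin{enumerate}
\item For any $L$, for almost every $y\in Y$, the following holds for \emph{every} $x\in\pi^{-1}(y)$. The measures $\mu^{*n}*\delta_x$ converge to $\mes_X$ if and only if $x$ is not $(R,0)$-singular for any $R$. The convergence is exponential if, for some $A$ and all large $R$, the point $x$ is not $(R,R^{-A})$-singular.
\item If $L$ is simple, $\Gamma$ is Zariski dense in $G$, and $\pi_*\nu$ is as in Theorem~\ref{thm:BH}(i), then $\cW(\mu^{*n}*\nu,\mes_X)$ decays exponentially.
\end{enumerate}
\end{coro}

\subsection{Idea of the proof}
Once the base has equidistributed, we may treat the base point as Haar random. Its lift to $X$ remains arbitrary. So we must describe all the points, above a random $y$, from which a test function is biased after $m$ steps.

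Suppose that $N$ is abelian. We first show that the biased points occupy few small balls in each fibre. This is the granulation phenomenon of \cite{BFLM}, which Kim \cite{Kim} adapted to horospheres. On a torus one would now run the walk backwards. Here the balls may depend wildly on $y$, and the main task is to exclude that.

We do so by following two nearby biased points, in the spirit of the exponential drift of \cite{BQ1}. Their displacement is a polynomial in the matrix of the walk, and the position in $Y$ turns out to be independent of all such polynomials at once. Hence the biased set is nearly invariant under many elements of $G$. By the product theorem of He and de Saxc\'e \cite{HS1}, many of these lie near a coset of a Levi subgroup. A closing argument then produces a singular point.

For the higher layers of $N$ we replace the second moment used in \cite{HLL} by a high moment. The abelian case counts the relations among vertical frequencies, up to a subexponential factor. Each relation contributes a multiple correlation on $M$. We bound it by quantitative equidistribution on nilmanifolds \cite{GT,Leng}, following an idea of Gorodnik and Spatzier \cite{GS}.

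\section{Examples}

\subsection{Affine lattices}
Let $L=\SL_d(\R)$, $\Lambda_L=\SL_d(\Z)$, $N=\R^d$ and $\Lambda_N=\Z^d$. A point of $X$ is an affine lattice $l\Z^d+\xi$, and $\cE_\Z=\Z$. It is singular when, for a small integer $q$, the set $\xi+\frac1q l\Z^d$ contains a point almost fixed by the steps of the walk. For a linear walk this says that $\xi$ is close to a torsion point of $\R^d/l\Z^d$. With $N=(\R^d)^k$ one obtains tori with $k$ marked points, and the same condition is imposed on small integer combinations of them.

\subsection{Non-abelian fibres}
The Jacobi group is the semidirect product of $\mathrm{Sp}_{2d}(\R)$ with the Heisenberg group. Here $L$ acts trivially on the centre. For an example with a large action on the centre, let $L=\SL_3(\R)$ act on the free two-step nilpotent group on three generators. This is the fibre that \cite[\S2.4]{HLL} singles out as beyond their growth condition. Corollary~\ref{cor:simple} covers both bundles, as well as those with free nilpotent fibres of any step on $d\ge2$ generators.

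\subsection{A non-example}
If $L$ fixes a non-zero vector of $V$, then $X$ has a circle factor on which $G$ acts by rotations. A finitely supported walk on it has polynomially many atoms at time $n$, so it cannot converge exponentially fast. Thus perfectness is necessary.

\section{The setup}

\subsection{Conventions}
We write $g_n$ for a random element of law $\mu^{*n}$, and put $Pf(x)=\EE f(g_1x)$ and $e(s)=e^{2\pi is}$. Constants $c,C>0$ depend only on $X$ and $\mu$ unless stated otherwise, and may change from line to line. By \eqref{eq:standing}, $\PP(|g_n|>e^{Cn})\le e^{-n}$. The Haar measure $\mes_L$ is normalised so as to induce $\mes_Y$.

We use the following standard facts. In a fixed representation, $\|g\|\le|g|^C$. We have $\mes_Y\{\hgt>R\}\ll R^{-c}$. The injectivity radius at $y$ is $\gg\hgt(y)^{-C}$, and $y$ has $O(R^C)$ representatives with $|l|\le R$. By the \emph{Remez inequality}, a non-zero polynomial $Q$ of bounded degree on a fixed ball of $\R^p$ or of $L$ satisfies $|Q|>r\sup|Q|$ outside a set of measure $O(r^c)$. We equip $L$-modules with Euclidean norms for which $L$ is closed under transposition. Orthogonal projections onto submodules are then equivariant.

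Two propositions will be proved by contradiction, along a sequence of counterexamples indexed by a length $m\to\infty$. In those proofs all objects may depend on $m$. We write $A\lesssim B$ if $A\le e^{o(m)}B$ uniformly in the remaining variables, and $A\approx B$ if $A\lesssim B\lesssim A$. A quantity is \emph{substantial} if it is $\gtrsim1$. An estimate holds \emph{typically} if, for every substantial $\kappa$, the term $o(m)$ in it can be chosen so that it holds with probability at least $1-\kappa$. An event of substantial probability keeps that property when we impose boundedly many typical estimates on it.

\subsection{Random matrix products}
The following form of the Furstenberg--Kifer theorem is proved in Appendix~\ref{sc:LD}.

\begin{lemm}\label{lm:LD}
Let $E$ be a finite dimensional $G$-module. There are $\Gamma$-submodules $0=E_0\subset\dots\subset E_r=E$ and numbers $\beta_1<\dots<\beta_r$, where $\beta_1$ is the least top exponent of a non-zero $\Gamma$-submodule, with the following property. Put
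\[|v|_n=\max_i e^{\beta_in}d(v,E_{i-1}).\]
For $\eps>0$, each of the following has probability $1-O_\eps(e^{-c(\eps)n})$.
\begin{enumerate}
\item $|g_nv|_p\le e^{\eps n}|v|_{n+p}$ for all $v\in E$ and $p\ge0$.
\item $\|g_nv\|\ge e^{-\eps n}|v|_n$, where $v$ is any given vector.
\end{enumerate}
If $\beta_1>0$, then for every small $\alpha>0$ there is $n_0$ such that $\EE\|g_{n_0}v\|^{-\alpha}\le\frac12\|v\|^{-\alpha}$ for all $v\neq0$.
\end{lemm}

Thus, if $n$ is comparable to $m$, we typically have $\|g_nv\|\approx|v|_n$. The lemma applies equally to $g_n^{-1}$. If $E=\bigoplus W$ is a sum of irreducible $L$-modules with top exponents $\lambda(W)$, then $|v|_n\asymp\max_We^{\lambda(W)n}\|v_W\|$, and $\lambda(W)>0$ unless $W$ is trivial. As $\bar\Gamma$ acts strongly irreducibly on $W$, we also have \cite[Proposition 3.11]{HS2}
\begin{equation}\label{eq:anti}
\PP\bigl(\|\bar g_nv\|\le r\,\|\bar g_n|_W\|\,\|v\|\bigr)\ll r^c\qquad(v\in W\setminus\{0\},\ r\ge e^{-n}).
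\end{equation}

The quantity $D_\chi(v)$ is the norm of $(\chi,v)$ in the $\Gamma$-module $E_*=(\cE\oplus V)/\cF$, to which Lemma~\ref{lm:LD} applies with the same proof. Since $\cF\cap V=0$,
\begin{equation}\label{eq:D}
|v|\ll D_\chi(v)+\|\chi\|,\qquad |v-v'|\ll D_\chi(v)+D_\chi(v').
\end{equation}
Every non-zero submodule of $E_*$ meets $V$, because $g(\chi,v)-(\chi,v)\in V$. Hence $\beta_1\ge\lambda_V$ for $E_*$.

\subsection{The base}
We need two known results on $Y$. The first is the recurrence estimate of Eskin and Margulis \cite{EM} (see also \cite{BH1}): for some $\alpha_0>0$,
\begin{equation}\label{eq:EM}
\EE\hgt(\bar g_ny)^{\alpha_0}\ll1+e^{-cn}\hgt(y)^C .
\end{equation}
The second is exponential mixing \cite{KM,KS}. Let $\mathfrak l_j$ be the simple ideals of the Lie algebra of $L$. There is a Sobolev norm such that, for smooth compactly supported $\psi$ and $l\in L$,
\begin{equation}\label{eq:mix}
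\Bigl|\int\psi(ly)\overline{\psi(y)}\,d\mes_Y-\Bigl|\int\psi\,d\mes_Y\Bigr|^2\Bigr|\ll\bigl(\min_j\|\Ad l|_{\mathfrak l_j}\|\bigr)^{-c}\|\psi\|_{\mathrm{Sob}}^2 .
\end{equation}

The point of the next lemma is that $Y_n$ does not depend on $\Phi$ or $S$. We may therefore choose them after $y$.

\begin{lemm}\label{lm:indep}
Fix $D$, and view $g_n$ in the matrix group $L\ltimes V$. There are sets $Y_n\subset Y$ with $\mes_Y(Y\setminus Y_n)\ll e^{-cn}$ such that the following holds for $y\in Y_n$. Let $\Phi\colon L\ltimes V\to\R^D$ be a polynomial map of degree at most $D$. Let $S$ be a set defined by at most $D$ polynomial inequalities of degree at most $D$. Let $F$ be a function on $Y\times\R^D$ of Lipschitz norm at most $R$, supported in $\{\hgt\le R\}\times B(R)$. Then
\[\Bigl|\EE\,1_S(g_n)\Bigl(F(\bar g_ny,\Phi(g_n))-\int_YF(y',\Phi(g_n))\,d\mes_Y(y')\Bigr)\Bigr|\ll R^Ce^{-cn}.\]
In particular $\cW(\bar\mu^{*n}*\delta_y,\mes_Y)\ll e^{-cn}$ for $y\in Y_n$.
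\end{lemm}

\begin{proof}
Let $g'_n$ be an independent copy of $g_n$. By two applications of Lemma~\ref{lm:LD}(ii), all the norms $\|\Ad(\bar g'_n\bar g_n^{-1})|_{\mathfrak l_j}\|$ exceed $e^{cn}$ outside an exponentially unlikely event. Expanding the square and using \eqref{eq:mix}, we get for any Borel set $T$
\begin{equation}\label{eq:var}
\int_Y\Bigl|\EE\,1_T(g_n)\Bigl(\psi(\bar g_ny)-\int\psi\,d\mes_Y\Bigr)\Bigr|^2d\mes_Y(y)\ll e^{-cn}\|\psi\|^2_{\mathrm{Sob}} .
\end{equation}
Let $\epsilon=e^{-c'n}$ with $c'$ small. We may assume $R\le1/\epsilon$. Take a smooth partition of unity $(\psi_i)$ on $\{\hgt\le1/\epsilon\}$ with supports of diameter at most $\epsilon$, whose cardinality and Sobolev norms are $O(\epsilon^{-C})$. Up to $O(R\epsilon)$, the function $F$ is a combination, with coefficients $O(R)$, of $O(\epsilon^{-C_0})$ functions $\psi_i\otimes1_Q$, where $Q$ is a cube.

The sets $S\cap\Phi^{-1}(Q)$ form a class of bounded Vapnik--Chervonenkis dimension. By Dudley's theorem \cite[\S7]{Du}, there is a family of $O(\epsilon^{-C})$ sets $T$ that approximates every member of this class up to $\mu^{*n}$-measure $\epsilon^{C_0+1}$. Let $Y_n$ be the set where the inner expectation in \eqref{eq:var} has modulus at most $\epsilon^{C_0+1}$ for all these $T$ and all $\psi_i$. On $Y_n$ the total error is $O(R\epsilon)$. By Chebyshev's inequality the complement has measure $O(\epsilon^{-C}e^{-cn})$.
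\end{proof}

We fix $D$ large enough for all later uses.

\subsection{Oscillatory integrals}
Here $V$ may be any $L$-module without non-zero fixed vectors, with a $\Lambda_L$-invariant lattice $\Delta$. By Borel's density theorem we can choose $\gamma_1=1,\gamma_2,\dots,\gamma_p\in\Lambda_L$ with the same linear span in $\End(V)$ as $L$. For $a\in V^*$, define a seminorm by $\|\zeta\|_a=\max_i|a(\gamma_i\zeta)|$.

\begin{lemm}\label{lm:osc}
Let $R\ge2$.
\begin{enumerate}
\item If $\psi$ has Lipschitz norm at most $R$ and is supported in $\{|l|\le R\}$, then
\[\Bigl|\int_L\psi(l)\,e(a(l^{-1}\zeta))\,dl\Bigr|\ll R^C\|\zeta\|_a^{-c}.\]
\item For $w,\xi\in V$ with $w\ne0$, and $0<r<1$,
\[\mes_L\{|l|\le R:\ l^{-1}w\in\xi+\Delta+B(r)\}\ll R^C(r+r/|w|)^c .\]
\item If $a\neq0$ is integral on $\Delta$, there is $\chi_a\in\cE_\Z$ with $\|\chi_a\|\ll\|a\|^C$ such that $|\chi_a\zeta|$ and $\|\zeta\|_a$ agree up to a factor $O(\|a\|^C)$, for all $\zeta$.
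\end{enumerate}
\end{lemm}

\begin{proof}
(i) A basis $(u_i)$ of nilpotent elements gives a polynomial chart $s\mapsto\prod\exp(s_iu_i)$ near $1\in L$. Cover the support by $O(R^C)$ right translates of it. The matrix coefficients of $V$ span a finite dimensional space containing no non-zero constant. So in each chart the phase is a polynomial of bounded degree with a non-constant coefficient $\gg R^{-C}\|\zeta\|_a$. Apply van der Corput's lemma \cite[Chapter VIII, \S2.2]{St}.

(ii) Choose $a$ in a basis of the dual lattice with $\|w\|_a\gg|w|$. Majorise the indicator function by a Fej\'er kernel of order $\asymp1/r$ in the variable $a(l^{-1}w-\xi)$, and apply (i) to the multiples of $a$.

(iii) The null space of $\|\cdot\|_a$ is a rational submodule. The elements of $\cE$ vanishing on it solve a linear system with integer coefficients $O(\|a\|^C)$, so they have a basis in $\cE_\Z$ of size $O(\|a\|^C)$. One of them, a projection, has exactly this kernel. That property is the non-vanishing of a minor, so it holds for a bounded integer combination $\chi_a$ of the basis. The comparison follows from Cramer's rule, applied to two integer matrices with the same kernel.
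\end{proof}

\subsection{Test functions}
Let $Z$ be the last non-trivial term of the lower central series of $N$, and put $X_0=G/Z\Lambda$. Let $U\subset\{|l|\le R\}$ be an open set that injects into $Y$. The map $(l,w)\mapsto lw$ identifies $U\times M$ with an open subset of $X$.

An \emph{elementary function} of complexity $R$ and frequency $a$ is a function $f(lw)=\varphi(l,w)$, extended by zero, where $\varphi$ is $R$-Lipschitz, supported in $U\times M$ and bounded by $1$, and
\[\varphi(l,zw)=e(a(z))\varphi(l,w)\qquad(z\in Z).\]
Here $a$ is a non-zero linear form on $Z$, integral on $Z\cap\Lambda_N$, with $\|a\|\le R$. Such an $f$ has mean zero and is $O(R^C)$-Lipschitz on $X$.

\begin{lemm}\label{lm:test}
Let $\nu$ be a probability measure on $X$ with image $\nu_0$ in $X_0$.
\begin{enumerate}
\item If $t\in(0,\frac12)$ and $\cW(\nu,\mes_X)>t$, then either $\cW(\nu_0,\mes_{X_0})>t^C$, or $|\int f\,d\nu|\ge t^C$ for an elementary $f$ of complexity $t^{-C}$.
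\item Let $\delta=e^{-C'm}$ with $C'$ large enough. Suppose $\cW(\nu_0,\mes_{X_0})\le\delta^2$, and let $\Omega\subset X_0$. With $\nu$-probability at least $1-\mes_{X_0}(\Omega)-O(\delta)$, the point $x$ is within $\delta$ of a point $x'$ not lying over $\Omega$. For such points, $|P^mf(x)-P^mf(x')|\ll e^{-m}$ for every elementary $f$ of complexity $e^m$.
\end{enumerate}
\end{lemm}

\begin{proof}
For (i), cut off the region $\hgt>t^{-C}$ by a Lipschitz function on $Y$ and use a partition of unity on the rest of $Y$. Approximate each piece by its Fej\'er means along $Z$, as in \cite[\S4.2]{HLL}. This produces $t^{-O(1)}$ terms. The cut-off and the terms of frequency zero are functions on $X_0$, and the other terms are elementary.

For (ii), test against $\min\{1,d(\cdot,X_0\setminus\Omega)/\delta\}$. The last assertion follows by discarding the event $|g_m|>e^{Cm}$.
\end{proof}

\section{The main argument}\label{sc:abelian}

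In this section $N=V$ is abelian, so that $X_0=Y$. We prove the following.

\begin{prop}\label{pr:abelian}
There is $C$ with the following property. Let $t\in(0,\frac12)$ and $n\ge C\log\frac1t$. Let $f$ be elementary of complexity $1/t$ and frequency $a$, and let $\nu$ be supported in $\{\hgt\le e^{n/C}\}$. Put $I=[n-C\log\frac1t,n]$. Suppose that
\[\Bigl|\int P^nf\,d\nu\Bigr|\ge t\qquad\text{and}\qquad\cW(\bar\mu^{*n'}*\pi_*\nu,\mes_Y)\le t^C\quad\text{for all }n'\in I .\]
Then there are integers $1\le q\le t^{-C}$ and $n''\in I$ such that, for a set of $x$ of $\nu$-measure at least $t^C$, some $v\in\Delta_x^{q\chi_a}$ satisfies
\[\PP\bigl(D_{q\chi_a}(g_{n''}\cdot_{q\chi_a}v)\le1\bigr)\ge t^C .\]
\end{prop}

It will follow from a statement about all the points above a random base point.

\begin{prop}\label{pr:key}
There is $c_0>0$ such that the following holds for every $\eps>0$, every sufficiently small $\eta>0$ and all sufficiently large $m$. Let $f$ be elementary of complexity $e^{\eta m}$ and frequency $a$. Put $\chi=\chi_a$ and
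\[\cS=\{x:\ D_{q\chi}(v)\le e^{-c_0m}\text{ for some }1\le q\le e^{\eps m}\text{ and }v\in\Delta_x^{q\chi}\}.\]
There are $n_1\le m$ and $\Omega\subset Y$ with $\mes_Y(\Omega)\le e^{-\eta m}$ such that
\[\pi(x)\notin\Omega\ \text{ and }\ |P^mf(x)|\ge e^{-\eta m}\quad\Longrightarrow\quad\PP(g_{n_1}x\in\cS)\ge e^{-2\eta m}.\]
\end{prop}

The constant $c_0$ and the length $n_1$ are specified in \S\ref{ss:drift}. Until the end of \S\ref{ss:close}, we fix $\eps$ and a sequence of counterexamples with $\eta\to0$ and $\eta m\to\infty$. The complexity of $f$ and the norm of $\chi$ are then $\lesssim1$.

Put $V'=\chi V$, $\Delta'=\chi\Delta\subset\Delta$, $G'=L\ltimes V'$, $\Lambda'=\Lambda_L\ltimes\Delta'$ and $X'=G'/\Lambda'$. The lattice $\Delta'$ has a basis of length $\lesssim1$. We write $(l,\xi)\in G'$ for the map $v\mapsto lv+\xi$, and identify $g\in G$ with its image $(\bar g,\chi\tau(g))$ in $G'$. Both $\cS$ and $f$ descend to $X'$, where
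\begin{equation}\label{eq:f}
f((l,\xi)\Lambda')=\psi(l)\,e(a'(l^{-1}\xi))\quad(l\in U),\qquad\|\zeta\|_{a'}\gtrsim|\zeta|\quad(\zeta\in V').
\end{equation}
Here $a=a'\circ\chi$. We work in $X'$ until the end of \S\ref{ss:close}. For $A\subset X'$, we write $A^{(\delta)}$ for the $\delta$-neighbourhood of $A$, and $A+B(r)$ for its thickening by translations of length at most $r$.

\subsection{The biased set is thin}
We first define balls adapted to the walk. Fix a faithful $L$-module $V_0\supset V$. For $z=(l,\zeta)\in G'$, view $z-1=(l-1,\zeta)$ as a matrix $(w,\zeta)$, with $w$ in the linear span of $L$ in $\End(V_0)$. Conjugation is given by
\[g(w,\zeta)g^{-1}=\bigl(\bar gw\bar g^{-1},\ \bar g\zeta-\bar g\,w\chi\,\bar g^{-1}\tau(g)\bigr).\]
So $(w,\zeta)\mapsto(w,w\chi,\zeta)$ is an equivariant embedding, of distortion $\lesssim1$, into a $G$-module $\End(V_0)\oplus\End(V)\oplus V$ that does not depend on $\chi$. Pull back the norms $|\cdot|_n$ of Lemma~\ref{lm:LD} and put $\gau z_n=|z-1|_n$. For $l\in L$ put $\bau l_n=|l-1|_n$, computed in $\End(V_0)$. Let $\omega_n=\mes_L\{\bau l_n\le1\}$.

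All lengths $n$ below are comparable to $m$. For given $z$ and $l$, typically
\begin{equation}\label{eq:gauge}
\|g_nzg_n^{-1}-1\|\approx\gau z_n,\qquad\|\bar g_nl\bar g_n^{-1}-1\|\approx\bau l_n .
\end{equation}
We record three properties.
\begin{enumerate}[label=(B\arabic*)]
\item We have $\bau{\bar z}_n\lesssim\gau z_n$. If $\gau z_n\lesssim1$, then $\gau{z'z^{-1}}_n\lesssim|z'-z|_n$. Hence $\gau{z^{-1}}_n\lesssim\gau z_n$ and $\gau{z'z}_n\lesssim\gau z_n+\gau{z'}_n$. The same holds in $L$.
\item Let $r\le1$ be substantial. If $\gau{z_j}_n\lesssim1$ for all $j$ and $\gau{z_jz_i^{-1}}_n>r$ for $i<j$, then there are $\lesssim1$ indices. The same holds in $L$. In particular $\mes_L\{\bau l_n\le r'\}\approx\omega_n$ whenever $r'\approx1$.
\item We have $\gau{gzg^{-1}}_n\le|g|^C\gau z_n$, $\ \gau z_n\le e^{C|n-n'|}\gau z_{n'}$ and $|(0,\zeta)|_n\gtrsim e^{\lambda_Vn}|\zeta|$.
\end{enumerate}
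For (B1), write $z'z^{-1}-1=(z'-z)z^{-1}$ and conjugate by one element that is typical for the finitely many matrices involved. Then (B2) follows by packing balls in a normed space of bounded dimension. Property (B3) follows from the definition of $|\cdot|_n$ and Lemma~\ref{lm:LD}.

An \emph{$n$-cell} is a set $\{zx:\gau z_n\le1\}\subset X'$. A set is \emph{$n$-thin} if it is covered by $\lesssim1/\omega_n$ such cells. If $x_i$ are the centres of these cells and $K\lesssim1$, then by (B2)
\begin{equation}\label{eq:mult}
\int_Y\#\{(i,l):\ l\pi(x_i)=y,\ \bau l_n\le K\}\,d\mes_Y(y)\lesssim1 .
\end{equation}
If $\delta\le e^{-Cn}$, the $\delta$-neighbourhood of a cell lies in $\{zx_i:\gau z_n\lesssim1\}$. By (B3), each pair $(i,l)$ then contributes a set of diameter $\lesssim e^{-\lambda_Vn}$ to the fibre over $y$. This proves:

\begin{lemm}\label{lm:fibre}
If $A$ is $n$-thin and $\delta\le e^{-Cn}$, then the fibre of $A^{(\delta)}$ over $y$ is covered by $b(y)$ balls of radius $e^{-\lambda_Vn}$, where $\int b\,d\mes_Y\lesssim1$.
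\end{lemm}

Let $\cB_n(\kappa)=\{|P^nf|\ge\kappa\}$. The identity $P^nf(x)=\EE P^{n'}f(g_{n-n'}x)$, the invariance of $\mes_Y$ and Markov's inequality give the following for $n'<n$.
\begin{enumerate}[label=(T)]
\item If $\mes_Y(Y'')\ge1-\kappa\kappa'/4$, then outside a set of base points of measure $\kappa'$, every $x\in\cB_n(\kappa)$ satisfies $\PP\bigl(g_{n-n'}x\in\cB_{n'}(\kappa/2)\cap\pi^{-1}Y''\bigr)\ge\kappa/4$.
\end{enumerate}

\begin{lemm}\label{lm:thin}
Let $n\le m$ be comparable to $m$, and let $\kappa$ be substantial. There is $Y'\subset Y$ of measure at least $1-\kappa$ such that $\cB_n(\kappa)\cap\pi^{-1}Y'$ is $n$-thin.
\end{lemm}

\begin{proof}
Fix $\theta>0$. We prove the statement for $n\ge\theta m$ and all substantial $\kappa$, with $\lesssim\Theta/\omega_n$ cells, where $\Theta=e^{C\theta m}$. Letting $\theta\to0$ slowly then gives the lemma.

If $n\le2\theta m$, take $Y'=\{\hgt\le K\}$ for a suitable $K\lesssim1$ and cover all of $\pi^{-1}Y'$. Otherwise put $k=\lfloor c_1n\rfloor$ and $n'=n-k$, where $c_1<\frac12$ is a small constant. We deduce the statement for $n$ from that for $n'$. Only $O_\theta(1)$ such steps are needed.

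Let $Y''$ be given by the statement for $n'$ and $\kappa^2/8$. Let $Y'$ be the intersection of $Y_n$ with the set provided by (T) for $\kappa'=\kappa/2$. Take points $x_1,\dots,x_J$ of $\cB_n(\kappa)\cap\pi^{-1}Y'$, none of which lies in the $n$-cell around an earlier one. It suffices to show $J\lesssim\Theta/\omega_n$.

By (T), there is a typical value $g$ of $g_k$ that sends $\gtrsim J\omega_{n'}/\Theta$ of these points into one $n'$-cell. For those points write $x_i=z_ix_*$ with $\gau{gz_ig^{-1}}_{n'}\le1$. Then $x_j=z_{ij}x_i$, where
\[z_{ij}=z_jz_i^{-1},\qquad\gau{z_{ij}}_n\lesssim e^{Ck}.\]
Let $r\le1$ be substantial and let $K\lesssim1$. Both are chosen below. By Lemma~\ref{lm:LD}(i), the sets $\{\bau l_n\le r\}\bar z_i$ all lie in $\bar g^{-1}\{\bau l_{n'}\lesssim1\}\bar g$. So a maximal disjoint family of them has $\lesssim\omega_{n'}/\omega_n$ members. Keep the indices whose sets meet the most popular member. By (B2), each $i$ has $\lesssim1$ indices $j$ with $\gau{z_{ij}}_n\le K$. We can therefore retain $J'\gtrsim J\omega_n/\Theta$ indices such that
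\[\bau{\bar z_{ij}}_n\lesssim r,\qquad K<\gau{z_{ij}}_n\lesssim e^{Ck}\qquad(i\ne j).\]
The implied factors in this display, and in the next two, do not depend on $r$ or $K$.

Fix $i\ne j$ and write $g_nz_{ij}g_n^{-1}=(h,0)(1,\zeta)$. Here $\zeta$ is a polynomial in $g_n$. If $r$ is small and $K$ is large, then by \eqref{eq:gauge}, outside probability $\kappa^2/20$, we have $\|h-1\|\lesssim r$ and $K\lesssim|\zeta|\lesssim e^{Ck}$. On this event \eqref{eq:f} gives
\[\bigl|f(g_nx_j)\overline{f(g_nx_i)}-F(\bar g_n\pi(x_i),\zeta)\bigr|\lesssim r,\qquad F(l\Lambda_L,\zeta)=|\psi(l)|^2e(a'(l^{-1}\zeta)).\]
Since $\pi(x_i)\in Y_n$, we may apply Lemma~\ref{lm:indep} to $F$, cut off at $|\zeta|\approx e^{Ck}$, and then Lemma~\ref{lm:osc}(i). We obtain
\[\bigl|\EE f(g_nx_j)\overline{f(g_nx_i)}\bigr|\le\kappa^2/4+e^{o(m)}\bigl(r+K^{-c}+e^{Ck-cn}\bigr).\]
For suitable $c_1$, $r$ and $K$, this is at most $\kappa^2/2$. Choose unit complex numbers $\epsilon_i$ with $\epsilon_iP^nf(x_i)\ge\kappa$. Then
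\[\kappa^2J'^2\le\EE\Bigl|\sum_i\epsilon_if(g_nx_i)\Bigr|^2\le J'+\kappa^2J'^2/2 .\]
Hence $J'\le2\kappa^{-2}\lesssim1$, as required.
\end{proof}

\subsection{Approximate symmetries}\label{ss:drift}
Let $c_2>0$ be a small constant, independent of $\eps$, and let $\eps'>0$ be small in terms of $c_2$ and $\eps$. Put
\[k=\lfloor c_2m\rfloor,\quad n_1=m-2k,\quad n_2=\lfloor\eps'm\rfloor,\quad\rho=e^{-2\lambda_Vk},\quad c_0=\lambda_Vc_2/20 .\]
Put $\delta_1=e^{-C_1k}\le\rho$, with $C_1$ so large that Lemma~\ref{lm:fibre} applies to the radius $\delta_1^{1/2}$ for all $n\le2k$. Finally put $\delta=\delta_1\rho e^{-2m}$.

With $\kappa=e^{-\eta m}$, the failure of Proposition~\ref{pr:key} gives a set $Y_*\subset Y$ of measure at least $\kappa$ and a measurable section $y\mapsto x(y)\in\cB_m(\kappa)$ over it, with $\PP(g_{n_1}x(y)\in\cS)\le\kappa/8$.

Apply Lemma~\ref{lm:thin} and (T) to the pairs $(n,n')=(2k,2k-n_2)$, $(m,2k)$ and $(m,m-k)$, in this order. At the second step, include the set of base points obtained at the first step among the conditions defining $Y''$, and then remove $\cS$. After deleting at most half of $Y_*$, we have $Y_*\subset Y_{n_1}$ and three sets with the following properties.
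\begin{itemize}
\item $A_0$ is $(m-k)$-thin, and $\PP(g_kx(y)\in A_0)\gtrsim1$ for $y\in Y_*$.
\item $A$ is $2k$-thin, disjoint from $\cS$ and of height $\lesssim1$, and $\PP(g_{n_1}x(y)\in A)\gtrsim1$ for $y\in Y_*$.
\item $A_1$ is $(2k-n_2)$-thin, and $\PP(g_{n_2}x\in A_1)\gtrsim1$ for $x\in A$.
\end{itemize}
We shall reach a contradiction by showing that $A$ meets $\cS$.

Put $A'=A^{(\delta_1/2)}$ and $A^+=A^{(\delta_1)}$. By Lemma~\ref{lm:fibre}, the fibre of $A^+$ over $y$ is covered by $b(y)$ balls of radius $\rho$. The space $\mathfrak B$ of all these balls, with $\mes_Y$ times counting measure, has mass $\lesssim1$.

For $K\ge1$, let $\Sigma(K)$ be the set of $z=(l,\zeta)\in G'$ with $|l|\le K$, $|\zeta|\le Ke^m$ and
\[\mes_Y\bigl(\pi\{x\in A':\ zx\in A'+B(K\rho)\}\bigr)\ge1/K .\]
Let $\mathfrak B_z\subset\mathfrak B$ be the set of balls containing such a point $x$. It has measure at least $1/K$.

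\begin{lemm}\label{lm:sym}
Let $K\lesssim1$.
\begin{enumerate}
\item There is $K'\lesssim1$ such that, if $z,z'$ are independent with the same law on $\Sigma(K)$, then $z'z^{-1}\in\Sigma(K')$ with substantial probability.
\item The translation parts of the elements of $\Sigma(K)$ above any $\delta$-ball of $L$ are covered by $\lesssim1$ balls of radius $\rho$.
\end{enumerate}
\end{lemm}

\begin{proof}
(i) By Cauchy--Schwarz, $\mathfrak B_z\cap\mathfrak B_{z'}$ has substantial measure with substantial probability. A ball in this intersection over $y$ yields a point $x_1\in A'$ over $\bar zy$ with $z'z^{-1}x_1\in A'+B(O(K^C\rho))$. The set of these $y$ has substantial measure. To see this, first discard the $y$ with $b(y)>2K\int b\,d\mes_Y$, which leaves every $\mathfrak B_z$ with measure at least $1/2K$.

(ii) Multiply on the left by elements of $L$ within $\delta$ of the identity, so that all the linear parts become one element $l$. This changes the translation parts by at most $\rho$. It preserves the defining property if $A'$ is replaced by $A^+$ and $K$ by $2K$. Let $(l,\zeta_i)$, $i\le J$, be some of the resulting elements.

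Discard a set of $y$ of measure $1/4K$, so that $b(y)$, $b(ly)$ and $\hgt(ly)$ are $\lesssim1$. The triples consisting of $y$, a ball over $y$ and a ball over $ly$ then have total mass $\lesssim1$. For each $i$, the triples in which $(l,\zeta_i)$ brings the first ball within $2K\rho$ of the second have mass at least $1/4K$. By Cauchy--Schwarz there is $J_0\lesssim1$ such that, if $J\ge J_0$, two of these sets have a substantial intersection. For those two indices,
\[l'^{-1}(\zeta_i-\zeta_j)\in\Delta+B(e^{o(m)}\rho)\]
on a substantial set of $l'$ with $|l'|\lesssim1$. Lemma~\ref{lm:osc}(ii) gives $|\zeta_i-\zeta_j|\lesssim\rho$. Thus any $J_0$ translation parts include two at distance $\lesssim\rho$, which proves (ii).
\end{proof}

The next lemma is the drift argument.

\begin{lemm}\label{lm:drift}
For some $K\lesssim1$, the projection of $\Sigma(K)$ to $L$ has substantial Haar measure.
\end{lemm}

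\begin{proof}
Let $\lambda_j$ be the top exponent on $\mathfrak l_j$. As $\mathfrak l_j$ is self-dual, it is also the top exponent of the inverse walk. Fix a non-zero nilpotent element of each $\mathfrak l_j$, and let $u_j$ be its conjugate by a uniformly random element of the unit ball of $L$. Put
\[p(s)=\exp\Bigl(\sum_js_je^{-\lambda_j(m-k)}u_j\Bigr).\]
For bounded $s$, \eqref{eq:gauge} shows that $\bau{p(s)}_{m-k}\lesssim1$, since the exponential is polynomial on nilpotent elements. Take further independent variables: $s$ and $s'$ uniform in the unit cube, $y_0$ of law $\mes_Y$, $g$ of law $\mu^{*n_1}$ and $g'$ of law $\mu^{*k}$. Put $y_s=\bar g'^{-1}p(s)y_0$, and $x_s=x(y_s)$ when $y_s\in Y_*$.

\emph{Step 1: nearby biased points.} Call $s$ good if
\[y_s\in Y_*,\qquad g'x_s\in A_0,\qquad|g'|\le e^{Ck},\qquad gx_s\in A .\]
The variables $y_s,g,g'$ are independent and $y_s$ has law $\mes_Y$. So $s$ is good with substantial probability.

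Fix a representation of each point of $A_0$ as a point of one of the covering cells, and accordingly write $g'x_s=z_sx_i$ with $\gau{z_s}_{m-k}\le1$. Give $s$ the colour $(i,l)$, where $l=p(s)^{-1}\bar z_s$. Then $l\pi(x_i)=y_0$ and $\bau l_{m-k}\lesssim1$. By \eqref{eq:mult}, the mean number of colours available at $y_0$ is $\lesssim1$. By Cauchy--Schwarz, with substantial probability $s$ and $s'$ are both good and have the same colour. In that case
\[x_{s'}=z_0x_s,\qquad z_0=g'^{-1}z_{s'}z_s^{-1}g',\qquad\bar z_0=\bar g'^{-1}p(s'-s)\bar g',\qquad\gau{z_0}_{n_1}\lesssim e^{Ck}.\]
Neither $z_0$ nor the colours depend on $g$. Put $z=gz_0g^{-1}$. Then $gx_s\in A\cap z^{-1}A$, and typically $\|z\|\le e^{Ck}$.

\emph{Step 2: forgetting the position.} We have shown that, with substantial probability, $(\bar gy_s,z)$ belongs to
\[T=\{(y,z):\ \|z\|\le e^{Ck},\ y\in\pi(A\cap z^{-1}A)\}.\]
Let $F=\max\{0,1-d(\cdot,T)/\delta_2\}$, where $\delta_2=\delta_1e^{-C'k}$. If $C'$ is large, then $F(y,z)>0$ with $z\in G'$ implies $y\in\pi(A'\cap z^{-1}A')$.

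Condition on all the variables except $g$, and apply Lemma~\ref{lm:indep} at $y_s\in Y_{n_1}$ with $\Phi(g)=gz_0g^{-1}$. The error is $e^{O(k)-cn_1}$, which is exponentially small if $c_2$ is small. So $\int F(y,z)\,d\mes_Y(y)$ is substantial with substantial probability. Moreover
\begin{equation}\label{eq:zbar}
\bar z=\exp\Bigl(\sum_j(s'_j-s_j)w_j\Bigr),\qquad w_j=e^{-\lambda_j(m-k)}\Ad(\bar g\bar g'^{-1})u_j .
\end{equation}
As $n_1+k=m-k$, typically $\|w_j\|\lesssim1$ and hence $|\bar z|\lesssim1$. Thus $z\in\Sigma(K)$ with substantial probability, for some $K\lesssim1$.

\emph{Step 3: filling $L$.} Let $\sigma$ be the unconditioned law of the exponential in \eqref{eq:zbar}. It is symmetric. Fix a power of two $d_0\ge\dim L$. Applying Lemma~\ref{lm:sym}(i) repeatedly, we find $K'\lesssim1$ such that the projection of $\Sigma(K')$ has substantial $\sigma^{*d_0}$-measure. It remains to show that, after removing any prescribed substantial mass, $\sigma^{*d_0}$ has density $\lesssim1$.

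For a given unit linear form $\phi$ on $\mathfrak l_j$, typically $|\phi(w_j)|\gtrsim1$. Indeed, two applications of Lemma~\ref{lm:LD}(ii) in the dual module give $\|\phi\circ\Ad(\bar g\bar g'^{-1})\|\gtrsim e^{\lambda_j(m-k)}$. The Remez inequality in the conjugating element then applies, because the conjugates of $u_j$ span $\mathfrak l_j$.

Now take $d_0$ independent copies $(w_{ij})_j$ of $(w_j)_j$. It follows that the vectors $w_{ij}$ with $i\le\dim\mathfrak l_j$ typically form a basis of the Lie algebra of determinant $\gtrsim1$. Consider the polynomial map
\[(s_{ij})\mapsto\prod_{i\le d_0}\exp\Bigl(\sum_js_{ij}w_{ij}\Bigr).\]
Its Jacobian with respect to Haar measure, in the variables $s_{ij}$ with $i\le\dim\mathfrak l_j$, is a polynomial of bounded degree in all the $s_{ij}$. It is $\gtrsim1$ at the origin, and so it is typically $\gtrsim1$ by the Remez inequality. When the other variables are frozen, B\'ezout's theorem bounds the number of regular preimages of a point. The change of variables formula concludes the proof.
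\end{proof}

We can now show that $A$ nearly contains a large piece of an orbit of a Levi subgroup.

\begin{lemm}\label{lm:levi}
There are $v,\xi\in V'$ and a set $L_*\subset L$ of substantial measure such that, for $l\in L_*$,
\[|l|\lesssim1\qquad\text{and}\qquad x_l:=(l,v+l\xi)\Lambda'\in A^++B(\rho^{1/3}).\]
\end{lemm}

\begin{proof}
By Lemma~\ref{lm:drift}, there are a $\delta$-separated set $\Xi\subset L$ with $\#\Xi\gtrsim\delta^{-\dim L}$ and elements $z(l)=(l,\zeta(l))\in\Sigma(K)$ for $l\in\Xi$. Lemma~\ref{lm:sym} verifies the hypothesis of Proposition~\ref{pr:cocycle}, with $T=\Sigma(K')$. So, after passing to a substantial proportion of $\Xi$,
\[|\zeta(l)-v+lu|\ll\rho^{1/2},\qquad|u|,|v|\lesssim e^m .\]
Projecting orthogonally, we may take $u,v\in V'$.

Some ball of $\mathfrak B$ lies in $\mathfrak B_{z(l)}$ for a substantial proportion of the $l$. Let $x_0=(l_0,\xi_0)\Lambda'$ be its centre, with $|l_0|\lesssim1$. For these $l$ we have $(l,v-lu)x_0\in A'+B(e^{o(m)}\rho^{1/2})$. Since
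\[(hl,v-hlu)=(1,v-hv)\,(h,0)\,(l,v-lu),\]
the same holds with $A^+$ in place of $A'$ when $l$ moves by at most $\delta/2$. The union of these balls has substantial measure. Translate it on the right by $l_0$, and put $\xi=l_0^{-1}(\xi_0-u)$.
\end{proof}

\subsection{The closing argument}\label{ss:close}

\begin{proof}[End of the proof of Proposition~\ref{pr:key}]
Let $g,g'$ be independent of law $\mu^{*n_2}$. We only consider values with $|g|,|g'|\le e^{Cn_2}$. Since $\eps'$ is small, all factors $e^{Cn_2}$ below are absorbed by small powers of $\rho$.

For $l\in L_*$, with substantial probability $gx_l$ lies in $A_1^{(\delta_1^{1/2})}+B(\rho^{1/4})$. By Lemma~\ref{lm:fibre}, the fibres of this set split into pieces of diameter at most $4\rho^{1/4}$, whose mean number is $\lesssim1$. For a piece $b$ put
\[H(b)=\EE\,\#\{l\in L_*:\ gx_l\in b\}.\]
The integral of $H$ over the space of pieces is substantial. By Cauchy--Schwarz, so is that of $H^2$. Expanding the square, we find a set $\mathcal C$ of quadruples $(g,g',l,\gamma)$, with $\gamma\in\Lambda_L$, such that
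\[l\in L_*,\qquad l':=\bar g'^{-1}\bar gl\gamma\in L_*,\qquad gx_l\text{ and }g'x_{l'}\text{ lie in one piece}.\]
It has substantial measure for the product of $\mu^{*n_2}\otimes\mu^{*n_2}\otimes\mes_L$ with counting measure. Each $(g,g',l)$ occurs with $\lesssim1$ values of $\gamma$, and always $|\gamma|\lesssim e^{Cn_2}$. Comparing the translation parts of the two points gives, on $\mathcal C$,
\begin{equation}\label{eq:close}
l^{-1}w+(1-\gamma)\xi\in\Delta'+B(r),\qquad w=v-(g^{-1}g')\cdot_\chi v,\quad r=\rho^{1/5}.
\end{equation}

By Lemma~\ref{lm:osc}(ii), applied for each $(g,g',\gamma)$, the quadruples with $|w|>r^{1/2}$ have measure $\lesssim e^{Cn_2}r^c$. This is exponentially small, and we discard them. Outside an exponentially unlikely event, $g^{-1}g'$ at least doubles the norm of $(\chi,v)$ in $E_*$, by Lemma~\ref{lm:LD}(ii). Since $g^{-1}g'(\chi,v)=(\chi,v-w)$, we conclude that
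\begin{equation}\label{eq:fixed}
D_\chi(v)\le r^{1/2}.
\end{equation}
In particular $|v|\lesssim1$ by \eqref{eq:D}.

By \eqref{eq:close}, every $\gamma$ that still occurs satisfies $(1-\gamma)\xi\in\Delta'+B(r^{1/3})$. These $\gamma$ have no common fixed vector $u\in V'\setminus\{0\}$. Otherwise $\bar g'^{-1}\bar glu=l'u$ on $\mathcal C$, so that $|\bar g'^{-1}\bar g(lu)|\lesssim|lu|$. For each $l$ this is exponentially unlikely.

Choose at most $\dim V'$ of these $\gamma$ without a common fixed vector. In a basis of $\Delta'$, the matrices $1-\gamma$ stack to an injective integer matrix with entries $\lesssim e^{Cn_2}$. Cramer's rule gives an integer $q$ with
\[1\le q\lesssim e^{Cn_2},\qquad q\xi\in\Delta'+B(r^{1/4}).\]
Take any $l\in L_*$. The affine lattice $\Delta^{q\chi}_{x_l}=l\Delta+qv+ql\xi$ contains a point at distance $\lesssim r^{1/4}$ from $qv$. There is $x\in A$ within $O(\rho^{1/3})$ of $x_l$. By \eqref{eq:fixed}, $\Delta_x^{q\chi}$ contains a point at which $D_{q\chi}\lesssim qr^{1/4}$. For small $\eps'$ this is at most $r^{1/5}\le e^{-c_0m}$, and $q\le e^{\eps m}$. So $x\in A\cap\cS$, a contradiction.
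\end{proof}

\subsection{Returning to the starting point}
We go back to $X$. The following is a Margulis function argument.

\begin{lemm}\label{lm:back}
There is $\alpha>0$ with the following property. Let $x\in X$ and $\chi\in\cE_\Z$, and let $v_0$ minimise $D_\chi$ on $\Delta^\chi_x$. For $n\ge C\log\hgt(x)$ and $r>0$,
\[\PP\bigl(D_\chi(g_n\cdot_\chi v)\le r\text{ for some }v\in\Delta_x^\chi\setminus\{v_0\}\bigr)\ll r^\alpha ,\]
uniformly in $x$ and $\chi$.
\end{lemm}

\begin{proof}
Let $U_n=\max_{v\ne v_0}D_\chi(g_n\cdot_\chi v)^{-\alpha}$. By \eqref{eq:D}, for any $x'$ all points of $\Delta^\chi_{x'}$ but at most one satisfy $D_\chi\gg\hgt(x')^{-C}$. Hence $\EE U_n\ll\hgt(x)^{C\alpha}$ for bounded $n$. Apply the last part of Lemma~\ref{lm:LD} in $E_*$ to the point realising $U_n$, and the moment condition to all the others. For small $\alpha$ this gives
\[\EE U_{n+n_0}\le\tfrac12\EE U_n+O\bigl(\EE\hgt(g_nx)^{C\alpha}\bigr).\]
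By \eqref{eq:EM}, $\EE U_n\ll1+e^{-cn}\hgt(x)^C$. Conclude by Markov's inequality.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:abelian}]
Apply Proposition~\ref{pr:key} with $\eps=\alpha c_0/2$ and a small $\eta<\alpha c_0/8$. Choose $m\asymp\log\frac1t$ large enough for that proposition and such that $e^{-\eta m}\le t/100$.

The set $\{|P^mf|\ge t/2\}$ has measure at least $t/2$ for $\mu^{*(n-m)}*\nu$. By Lemma~\ref{lm:test}(ii), with probability at least $t/4$ the walk at time $n-m$ is at a point $x$ within $e^{-C'm}$ of a point $x'$ satisfying $\PP(g_{n_1}x'\in\cS)\ge e^{-2\eta m}$.

By \eqref{eq:D}, the points $v$ in the definition of $\cS$ have $|v|\le e^{Cm}$. So if $C'$ is large, $|g_{n_1}|\le e^{Cm}$ and $g_{n_1}x'\in\cS$, then $g_{n_1}x$ satisfies the definition of $\cS$ with the threshold doubled. Put $n''=n-m+n_1$. For some $q\le e^{\eps m}$, with $x$ now of law $\nu$, we obtain
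\[\PP\bigl(D_{q\chi_a}(g_{n''}\cdot_{q\chi_a}v)\le2e^{-c_0m}\text{ for some }v\in\Delta_x^{q\chi_a}\bigr)\ge e^{-(3\eta+\eps)m}.\]
As $3\eta+\eps<\alpha c_0$, Lemma~\ref{lm:back} shows that the points $v\ne v_0$ account for less than half of this lower bound. The proposition follows with $v=v_0$.
\end{proof}

\section{The higher layers}

In this section $N$ has step $\ell\ge2$. No new obstruction appears.

\begin{prop}\label{pr:nil}
For every sufficiently small $\eta>0$ and all large $m$, the following holds. If $f$ is elementary of complexity $e^{\eta m}$, then the image of $\{|P^mf|\ge e^{-\eta m}\}$ in $X_0$ has measure at most $e^{-\eta m}$.
\end{prop}

\subsection{Reduction to a moment estimate}
Take a sequence of counterexamples with $\eta\to0$, and put $\kappa=e^{-\eta m}$. By Fubini's theorem there is $y=l_0\Lambda_L$, with $|l_0|\lesssim1$ and $y\in Y_n$ for all $n\ge m/2$, such that a substantial set of $Z$-orbits in $M$ contain a point $w$ with $|P^mf(l_0w)|\ge\kappa$.

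When $\bar gy\in U\Lambda_L$, write $\bar gl_0=l_g\gamma_g$ with $l_g\in U$ and $\gamma_g\in\Lambda_L$. Then
\[f(gl_0w)=\varphi(l_g,T_gw),\qquad T_gw=n_g\gamma_g(w),\]
for some $n_g\in N$. Put $\psi(l)=\min\{1,4\kappa^{-1}\sup_w|\varphi(l,w)|\}$, with $\psi(l_g)=0$ when $l_g$ is undefined.

Write $Z=Z^L\oplus Z_1$, where $Z_1$ has no non-zero fixed vector. This splitting is rational. Let $S$ be a set of $g$, of $\mu^{*m}$-measure at least $1-\kappa/4$, defined by inequalities $\|\bar g|_W\|\approx e^{\lambda(W)m}$ for the irreducible summands $W$ of $Z_1$. We use Hilbert--Schmidt norms here, so that Lemma~\ref{lm:indep} applies to $S$. Put
\[\cG=\{g\in S:\psi(l_g)=1\},\qquad F(w)=\EE\,1_\cG(g)\,\varphi(l_g,T_gw),\]
where $g$ has law $\mu^{*m}$. Then $|F(w)-P^mf(l_0w)|\le\kappa/2$.

Suppose that $a_1=a|_{Z_1}$ is non-zero. Apply Lemma~\ref{lm:osc}(iii) to $Z_1$ and $\Delta_1=Z_1\cap\Lambda_N$. As before put $\chi=\chi_{a_1}$, $a_1=a'\circ\chi$ and $V'=\chi Z_1$, and define
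\[\T=V'/\chi\Delta_1,\qquad\mathfrak v=\operatorname{vol}\{\zeta\in V':|\zeta|_m\le1\}\ge e^{-Cm}.\]
The torus $\T$ has volume $\approx1$ and diameter $\lesssim1$. If $a_1=0$, let $\T$ be a point and $\mathfrak v=1$.

The function $|F|$ is invariant under $Z^L$ and $\ker\chi$, so along each $Z$-orbit it is given by a function on $\T$. For $g\in\cG$ we have $|a'(\gamma_g\zeta)|\lesssim|\zeta|_m$. Hence a value $|F|\ge\kappa/2$ persists, up to a factor two, on a subset of $\T$ of measure $\gtrsim\mathfrak v$. For each fixed $k$, therefore,
\begin{equation}\label{eq:lower}
\int_M|F|^{2k}\gtrsim\mathfrak v .
\end{equation}

To bound this moment from above, take $2k$ independent copies $g^{(i)}$ of $g$, with associated $l_i,\gamma_i,n_i,T_i$. Let $\epsilon_i=(-1)^i$. Let $\varphi_i$ be $\varphi(l_i,\cdot)$ for even $i$, and its conjugate for odd $i$. Let $\mathcal A$ be the event that all the $g^{(i)}$ lie in $\cG$. Then
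\begin{equation}\label{eq:expand}
\int_M|F|^{2k}=\EE\,1_{\mathcal A}I,\qquad I=\int_M\prod_{i\le2k}\varphi_i(T_iw)\,dw .
\end{equation}
Translation by $Z$ shows that $I=0$ unless $\sum_i\epsilon_i\,a\circ\gamma_i=0$.

\begin{lemm}\label{lm:count}
For large even $k$, we have $\PP(\mathcal A,\ \sum_i\epsilon_i\,a\circ\gamma_i=0)\lesssim\mathfrak v$.
\end{lemm}

\begin{lemm}\label{lm:corr}
For large $k$ there is $c_k>0$ such that $\PP(\mathcal A,\ |I|>e^{-c_km})\lesssim e^{-m}\mathfrak v$.
\end{lemm}

These lemmas bound \eqref{eq:expand} by $e^{o(m)}(e^{-c_km}+e^{-m})\mathfrak v$. This contradicts \eqref{eq:lower} and proves Proposition~\ref{pr:nil}.

\subsection{Counting vertical relations}

\begin{proof}[Proof of Lemma~\ref{lm:count}]
We may assume $a_1\ne0$. Define functions on $\T$ by
\[\Psi(\xi)=\EE\,\psi(l_g)e(a'(\gamma_g\xi)),\qquad\Psi_S(\xi)=\EE\,1_S(g)\psi(l_g)e(a'(\gamma_g\xi)).\]
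Their Fourier coefficients are non-negative, so the probability in question is at most $\int_\T|\Psi|^k|\Psi_S|^k$. Let $\eps_0>0$ be a small constant, and put $O=\{\zeta\in V':|\zeta|_m\le2e^{\eps_0m}\}$.

First let $\zeta\in2O$. The phase of $\Psi_S(\zeta)$ is $a'(l_g^{-1}\bar gl_0\zeta)$, and $|\bar gl_0\zeta|\lesssim e^{\eps_0m}$ on $S$. If $\eps_0$ is small, Lemmas~\ref{lm:indep} and \ref{lm:osc}(i) give
\[|\Psi_S(\zeta)|\lesssim e^{-cm}+\EE\,1_S(g)\min\{1,|\bar gl_0\zeta|^{-c}\}\lesssim(1+|\zeta|_m)^{-c}.\]
The last step uses \eqref{eq:anti} in the summand that dominates $|\zeta|_m$. Hence $\int_{2O}|\Psi_S|^k\lesssim\mathfrak v$ for large $k$. The same bound holds on every translate of $O$. Indeed, $1_O*1_O/\operatorname{vol}(O)$ is bounded below on $O$ and above by $1_{2O}$, and it has non-negative Fourier transform. Since $|\Psi_S|^k$ has non-negative Fourier coefficients, its integral against a translate of this weight is largest at the origin.

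Next we locate the large values of $\Psi$. Consider the walk $\bar\mu$ on the torus bundle $(L\ltimes Z_1)/(\Lambda_L\ltimes\Delta_1)$, and the elementary function $f_1(lw)=\psi(l)e(a_1(w))$. Then $\Psi(\chi\xi)=P^mf_1(l_0\xi)$ for $\xi\in Z_1$. Let $c_3>0$ be small in terms of $\eps_0$, and suppose that $|\Psi(\chi\xi)|\ge t\ge e^{-c_3m}$.

We apply Proposition~\ref{pr:abelian} to the Dirac mass at $l_0\xi$, with a parameter $\approx t$. Its hypothesis on the base holds because $y\in Y_n$ for $n\ge m/2$. We get $q\lesssim t^{-C}$ and $v\in l_0(\Delta_1+q\chi\xi)$ such that $\PP(|\bar g_{n''}v|\le1)\gtrsim t^C$, where $0\le m-n''\le Cc_3m+o(m)$. Lemma~\ref{lm:LD}(ii), with $\eps=\eps_0/2$, then gives $|l_0^{-1}v|_m\le e^{\eps_0m}$.

Thus $\chi\xi$ is within $|\cdot|_m$-distance $e^{\eps_0m}$ of $q^{-1}\Delta_1$. As $\T$ has diameter $\lesssim1$, the set $\{|\Psi|\ge t\}$ is covered by $\lesssim t^{-C}$ translates of $O$. Summing over dyadic $t$,
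\[\int_\T|\Psi|^k|\Psi_S|^k\lesssim e^{-c_3km}+\sum_{t\ \mathrm{dyadic}}t^{k-C}\,\mathfrak v\lesssim\mathfrak v\]
for large $k$.
\end{proof}

\subsection{Multiple correlations}
We use the main theorem of Leng \cite{Leng}, a refinement of the theorem of Green and Tao \cite{GT}, in the following special case.

\begin{quoted}\label{thm:Leng}
Let $H/\Lambda_H$ be a nilmanifold of step $\ell$, and let $H_\ell$ be the last non-trivial term of the lower central series. There is $C$ such that the following holds for $\delta\in(0,\frac1{10})$. Let $\Phi$ have Lipschitz norm at most $1/\delta$ and transform under $H_\ell$ by a non-zero frequency $\vartheta$ of size at most $1/\delta$. Suppose that $|\frac1J\sum_{j\le J}\Phi(h_0h^j\Lambda_H)|\ge\delta$, where $h_0,h\in H$ and $J>\delta^{-C}$. Then there are horizontal characters of size at most $\delta^{-C}$, whose values at $h$ are within $\delta^{-C}/J$ of $\Z$, such that $\vartheta$ vanishes on $[\cdots[[u_1,u_2],u_3],\dots,u_\ell]$ for all $u_1,\dots,u_\ell$ in their common kernel.
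\end{quoted}

\begin{proof}[Proof of Lemma~\ref{lm:corr}]
Let $\theta>0$ be small in terms of $k$. A \emph{short relation} is a tuple $(b_i)_{i\le2k}$ of integral linear forms on $V$, of norm at most $e^{\theta m}$, with $\sum_ib_i\circ\gamma_i=0$. Let $\mathcal R$ be the span of the short relations.

\emph{Many relations are unlikely.} Suppose that $\dim\mathcal R\ge k$, and pick $k$ independent short relations. There are at most $e^{C_k\theta m}$ choices. Fix one. At least $k/\dim V$ indices $i$ occur as the last non-zero position of an element of its span. By Cramer's rule, that element can be taken integral of norm at most $e^{C_k\theta m}$.

Given the earlier $g^{(j)}$, such an element prescribes the value $b'$ of $b_i\circ\gamma_i$, which must be a non-zero integral form. This forces
\[\|b'\circ l_0^{-1}\circ(\bar g^{(i)})^{-1}\|=\|b_i\circ l_i^{-1}\|\lesssim e^{C_k\theta m}.\]
By Lemma~\ref{lm:LD}(ii) in $V^*$, for small $\theta$ this has conditional probability $O(e^{-cm})$, with $c$ independent of $k$. Therefore
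\[\PP(\mathcal A,\ \dim\mathcal R\ge k)\lesssim e^{(C_k\theta-ck/\dim V)m}\le e^{-m}\mathfrak v ,\]
if we choose $k$ large and then $\theta$ small.

\emph{Few relations give cancellation.} Suppose that $\dim\mathcal R<k$ and $|I|>\delta=e^{-c_km}$. Choose $h\in N$ acting ergodically, and hence uniquely ergodically, on $M$. Then $I$ is the limit of the averages of $\bigotimes_i\varphi_i$ along the sequence $(n_i\gamma_i(h)^j)_i$ in $M^{2k}$. Apply Theorem~\ref{thm:Leng} with $\vartheta=(\epsilon_ia)_i$ and let $J\to\infty$.

One family of characters $(b_i)$ occurs for infinitely many $J$. Its members satisfy $\sum_ib_i(\gamma_ih)\in\Z$, so $\sum_ib_i\circ\gamma_i=0$ by the choice of $h$. If $c_k$ is small, they are short relations. So $\vartheta$ vanishes on the $\ell$-fold commutators of the annihilator $\mathcal K\subset V^{2k}$ of $\mathcal R$.

The quotient $V^{2k}/\mathcal K$ has dimension less than $k$. Choose a set $J_1$ of fewer than $k$ indices whose copies of $V$ span it. Among the other indices, choose a set $J_2$ of fewer than $k$ whose copies span the same subspace as all the copies outside $J_1$. Take $i\notin J_1\cup J_2$, and $v_1,\dots,v_\ell\in V$ whose iterated commutator is not killed by $a$.

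There is $u_1\in\mathcal K$ supported in $J_1\cup\{i\}$ with $i$-th coordinate $v_1$. For $p\ge2$ there is $u_p\in\mathcal K$ supported in $J_2\cup\{i\}$ with $i$-th coordinate $v_p$. Their iterated commutator is supported at $i$, so $\vartheta$ does not vanish on it. This is a contradiction.
\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We argue by induction on the step of $N$. By Lemma~\ref{lm:test}(i), with $t_1=t^{O(1)}$, there are two cases. Either the image of $\mu^{*n}*\nu$ in $X_0$ is at distance more than $t_1$ from Haar measure, or $|\int P^nf\,d\nu|\ge t_1$ for an elementary $f$ of complexity $1/t_1$.

Suppose that $N$ is abelian. The first case is alternative (i). In the second case, if (i) fails, Proposition~\ref{pr:abelian} applies. It gives a non-zero $\chi\in\cE_\Z$ of norm $t^{-O(1)}$, a time $n''=n-O(\log\frac1t)$, and a set of $x$ of measure $t^{O(1)}$ for which some $v\in\Delta^\chi_x$ satisfies $\PP(D_\chi(g_{n''}\cdot_\chi v)\le1)\ge t^{O(1)}$.

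Apply Lemma~\ref{lm:LD}(ii) in $E_*$ with $\eps=(\lambda_V-\lambda)/2$. If $C$ is large, the exceptional probability there is smaller than this power of $t$. Hence
\[D_\chi(v)\le e^{-(\lambda_V-\eps)n''}\le e^{-\lambda n},\]
which is alternative (ii).

Suppose now that $N$ is not abelian. In the second case, take $m\asymp\log\frac1t$ large enough for Proposition~\ref{pr:nil} and such that $e^{-\eta m}\le t_1/100$. By that proposition and Lemma~\ref{lm:test}(ii), the image of $\mu^{*(n-m)}*\nu$ in $X_0$ is at distance more than $e^{-O(m)}$ from Haar measure. Otherwise we would have $|\int P^nf\,d\nu|<t_1$.

So in both cases the walk on $X_0$ is $t^{O(1)}$-far from equidistribution at a time $n-O(\log\frac1t)$. Apply the induction hypothesis to $X_0$, with an exponent in $(\lambda,\lambda_V)$. The spaces $X$ and $X_0$ have the same base, and a point of $X$ is singular exactly when its image in $X_0$ is. Enlarging $C$ finishes the proof.
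\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:simple} and \ref{cor:general}]
If $\Gamma$ is Zariski dense in $G$, then $\cF=0$ and $D_\chi(v)\gg\|\chi\|\gg1$ for non-zero $\chi\in\cE_\Z$. In that case alternative (ii) is impossible for large $n$.

For Corollary~\ref{cor:simple}, apply Theorem~\ref{thm:main} to $\delta_x$. In alternative (i) we may assume $n'\ge n/2$. Theorem~\ref{thm:BH}(ii) then gives $|\log d(\pi x,O_R)|\gg n$ for some $R=t^{-O(1)}$. This distance is at most $\log\hgt(x)+O(1)$, so it is exponentially small. The second assertion follows by taking $t=\hgt(x)e^{-n/C}$.

For Corollary~\ref{cor:general}(i), note that almost every $y$ lies in $Y_n$ for all large $n$. For such $y$, alternative (i) fails when $n$ is large and $t\ge e^{-cn}$. If the walk does not equidistribute, then for a fixed $R$ the point $x$ is $(R,e^{-\lambda n})$-singular for infinitely many $n$. By \eqref{eq:D} only finitely many pairs $(\chi,v)$ are involved, so $x$ is $(R,0)$-singular. The converse was noted in the introduction. The exponential rate follows by taking $t=e^{-c'n}$ with $c'$ small.

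The same choice of $t$, with Theorem~\ref{thm:BH}(i), proves Corollary~\ref{cor:general}(ii).
\end{proof}

\appendix

\section{A large deviation estimate}\label{sc:LD}

\begin{proof}[Proof of Lemma~\ref{lm:LD}]
We use two results of Furstenberg and Kifer \cite{FK}. The top exponent of an extension is the larger of those of the submodule and the quotient. The mean expansion of a stationary measure on projective space is at least the least top exponent of a non-zero submodule.

Define $E_i/E_{i-1}$ as the largest non-zero $\Gamma$-submodule of $E/E_{i-1}$ with minimal top exponent, and call that exponent $\beta_i$. By the first result, the $\beta_i$ increase strictly, and $\beta_i$ is the top exponent on $E_i$.

By \cite[Theorem A.1]{HLL}, outside an exponentially unlikely event we have $\|g_n|_{E_i}\|\le e^{(\beta_i+\eps/2)n}$ for all $i$. Write $v=\sum v_i$ with $v_i\in E_i\cap E_{i-1}^\perp$. Then $\|v_i\|\le e^{-\beta_i(n+p)}|v|_{n+p}$ and $|g_nv_i|_p\le e^{\beta_ip}\|g_nv_i\|$. This gives (i).

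By the second result and the Krylov--Bogolyubov argument, there is $n_0$ such that
\[\EE\log\frac{\|g_{n_0}v\|}{\|v\|}\ge(\beta_i-\eps/3)n_0\qquad\text{for all non-zero }v\in E/E_{i-1}.\]
The moment condition and a Taylor expansion then give, for all small $\alpha>0$,
\[\EE\|g_{n_0}v\|^{-\alpha}\le e^{-\alpha(\beta_i-\eps/2)n_0}\|v\|^{-\alpha}.\]
Iterating this inequality proves the last assertion. Together with Markov's inequality, it also proves (ii).
\end{proof}

\section{Approximate cocycles}

Write $\cN_\delta$ for the covering number by $\delta$-balls. We use the product theorem for perfect groups.

\begin{quoted}[He--de Saxc\'e {\cite[Theorem 1.2]{HS1}}]\label{thm:prod}
A connected perfect Lie group $H$ has a neighbourhood of the identity with the following property. For $\kappa>0$ there is $\epsilon>0$ such that, for small $\delta$, a subset $Q$ of this neighbourhood satisfies $\cN_\delta(QQQ)\ge\delta^{-\epsilon}\cN_\delta(Q)$ provided that:
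\begin{enumerate}
\item $\cN_\delta(Q)\le\delta^{-\dim H+\kappa}$;
\item in the quotient by any proper closed connected normal subgroup, the image of $Q$ has $r$-covering number at least $\delta^\epsilon r^{-\kappa}$ for all $r\ge\delta$;
\item $Q$ is not contained in the $\delta^\epsilon$-neighbourhood of a proper closed connected subgroup.
\end{enumerate}
\end{quoted}

We also use Tao's Balog--Szemer\'edi--Gowers theorem \cite[Theorem 6.10]{Tao}, in the following form. Let $Q_0$ be a $\delta$-separated subset of a fixed compact set. Suppose that, for $\gtrsim(\#Q_0)^2$ pairs, $z'z^{-1}$ lies in a set of $\delta$-covering number $\lesssim\#Q_0$. Then there are $z_0\in Q_0$ and $Q\subset z_0^{-1}Q_0$ with $\#Q\gtrsim\#Q_0$ and $\cN_\delta(QQQ)\lesssim\#Q_0$. Indeed, Cauchy--Schwarz shows that the multiplicative energy of $Q_0$ and $Q_0^{-1}$ at scale $\delta$ is $\gtrsim(\#Q_0)^3$. Tao's theorem then places a substantial part of $Q_0$ in a left translate of an approximate group of comparable size.

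\begin{prop}\label{pr:cocycle}
Let $\rho\le e^{-cm}$ and $e^{-Cm}\le\delta\le\rho e^{-2m}$. Let $\Xi\subset\{|l|\lesssim1\}$ be $\delta$-separated with $\#\Xi\gtrsim\delta^{-\dim L}$. For $l\in\Xi$ let $z(l)=(l,\zeta(l))\in L\ltimes V$, with $|\zeta(l)|\lesssim e^m$. Suppose that there is $T\subset L\ltimes V$ such that:
\begin{enumerate}
\item the translation parts of $T$ above any $\delta$-ball are covered by $\lesssim1$ balls of radius $\rho$;
\item in every subset of $\Xi$, a substantial proportion of the pairs satisfy $z(l')z(l)^{-1}\in T$.
\end{enumerate}
Then there are $u,v\in V$ of norm $\lesssim e^m$ such that $|\zeta(l)-v+lu|\ll\rho^{1/2}$ for a substantial proportion of $l\in\Xi$.
\end{prop}

\begin{proof}
The hypotheses pass to substantial subsets of $\Xi$ and to quotients of $V$. Treating the irreducible summands in turn, we may assume that $V$ is irreducible. Put $H=L\ltimes V$.

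Suppose that $|\zeta(l)-v+lu|\le R$ on $\Xi$, where $\rho^{1/2}<R\lesssim e^m$ and $|u|,|v|\lesssim e^m$. Initially this holds with $u=v=0$. We show that $R$ can be reduced by a factor $e^{-c'm}$, with $c'>0$ fixed, by passing to a substantial subset and changing $u$ and $v$ by $\lesssim R$. A bounded number of such steps proves the proposition.

Let $\epsilon_0$ be a small constant. We may assume that $\Xi$ lies within $\epsilon_0$ of a point $l_0$. Put $r=\rho/R\le\rho^{1/2}$ and $b(l)=\epsilon_0R^{-1}(\zeta(l)-v+lu)$. Let $Q_0$ consist of the elements $(ll_0^{-1},b(l)+w)$, where $l\in\Xi$ and $w$ runs over a $\delta$-net of $B(r)$. It lies near the identity, it is $\gg\delta$-separated, and
\[\#Q_0\approx\delta^{-\dim H}r^{\dim V}.\]
If $z(l')z(l)^{-1}=(h,\zeta)$, then $b(l')-hb(l)=\epsilon_0R^{-1}(\zeta-v+hv)$. As $h$ ranges over a $\delta$-ball, $hv$ varies by at most $\rho$. So (i) and (ii) show that $Q_0$ satisfies the hypothesis of Tao's theorem. Let $z_0$ and $Q$ be given by it.

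The set $Q$ satisfies condition (i) of Theorem~\ref{thm:prod} for a fixed $\kappa>0$, because $r\le\rho^{1/2}$. The $\delta$-neighbourhood of its projection $\bar Q$ has substantial measure in $L$. This gives condition (ii), since a proper normal subgroup of $H$ cannot surject onto $L$. Hence $Q$ lies within $\delta^\epsilon$ of a proper closed connected subgroup $H_1$.

We claim that $H_1$ surjects onto $L$. Otherwise its image is a proper normal subgroup, or lies in the proper normaliser of its Lie algebra. Either way it lies in the zero set of a non-zero polynomial of bounded degree on $L$. By the Remez inequality, its $O(\delta^\epsilon)$-neighbourhood has exponentially small measure in the unit ball. This contradicts the size of $\bar Q$.

So the Lie algebra of $H_1$ meets $V$ in a proper submodule, which is zero. By the conjugacy of Levi subgroups, $H_1=\{(h,u_1-hu_1):h\in L\}$ for some $u_1\in V$. Every $(h,b)\in Q$ satisfies
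\[|b-u_1+hu_1|\ll\delta^\epsilon(1+|u_1|).\]
Here $b$ is bounded. The Remez inequality for $h\mapsto u_1-hu_1$ gives $|u_1|\lesssim1+\delta^\epsilon|u_1|$, and hence $|u_1|\lesssim1$.

The coset $z_0H_1$ has the form $\{(h,v_1-hu_1)\}$ with $|v_1|\lesssim1$. So a substantial proportion of $l\in\Xi$ satisfy
\[|b(l)-v_1+ll_0^{-1}u_1|\lesssim\delta^\epsilon+r .\]
Replace $v$ by $v+Rv_1/\epsilon_0$ and $u$ by $u+Rl_0^{-1}u_1/\epsilon_0$. The new error is $\lesssim(\delta^\epsilon+\rho^{1/2})R$, as required.
\end{proof}

\end{document}
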